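\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\FP}{\operatorname{FPdim}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\coev}{\mathrm{coev}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\Qpb}{\overline{\mathbb Q}_p}
\newcommand{\Zpb}{\overline{\mathbb Z}_p}
\newcommand{\Fpb}{\overline{\mathbb F}_p}
\newcommand{\B}{\mathcal B}
\newcommand{\C}{\mathcal C}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
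\newcommand{\M}{\mathcal M}
\newcommand{\Z}{\mathcal Z}
\newcommand{\V}{\mathbb V}
\newcommand{\one}{\mathbf 1}
\newcommand{\m}{\mathfrak m}

\begin{document}

\title{Good primes for fusion categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Etingof and Gelaki showed that a group-theoretical fusion category has a
semisimple reduction modulo $p$ exactly when $p$ divides the dimension of no
simple object. We extend this criterion to all weakly group-theoretical
categories and to all weakly integral braided categories. We also prove that an
arbitrary fusion category has a semisimple reduction modulo every prime not
dividing its global dimension. In particular, every prime factor of the
dimension of a simple module over a semisimple Hopf algebra divides the
dimension of the algebra. Along the way we show that semisimple reductions are
unique, that module categories always reduce, and that the link invariants of a
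ribbon fusion category are algebraic integers.
\end{abstract}

\maketitle

\section{Introduction}

Let $\C$ be a fusion category over $\Qb$, let $p$ be a prime, and fix an
embedding $\Qb\subset\Qpb$. Following Etingof and Gelaki \cite{EG}, we call $p$
{\bf good} for $\C$ if $\C\otimes\Qpb$ is the generic fiber of a semisimple
rigid tensor category over $\Zpb$, and {\bf bad} otherwise. The special fiber is
a fusion category over $\Fpb$ with the same Grothendieck ring, called a
{\bf good reduction} of $\C$.

If $p$ is good, then the squared norm $|V|^2$ of every simple object is a
$p$-adic unit \cite[Proposition 2.4]{EG}. The main theorem of \cite{EG}
(Theorem 3.5 there) is the converse for group-theoretical categories. An example
of Snyder \cite[Example 4.5]{EG} shows that the converse does not hold for all
fusion categories. We prove the following.

\begin{enumerate}
\item[(A)] If $\C$ is weakly group-theoretical, or weakly integral and braided,
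then $p$ is bad if and only if $p$ divides $\FP(V)^2$ for some simple $V$
(Theorems \ref{wgt} and \ref{braided}).
\item[(B)] For every fusion category $\C$, a prime which is relatively prime to
$\dim(\C)$, or just to $\dim(\C_\ad)$, is good (Theorem \ref{global} and
Corollary \ref{adjoint}).
\item[(C)] A good reduction is unique, and a prime which is good for $\C$ is
good for every $\C$-module category (Theorem \ref{modules}).
\end{enumerate}

This answers Questions 5.1 (all three parts), 5.2(ii), 5.3 and 5.5 of \cite{EG}
affirmatively. Question 5.2(i), which asks for (A) for all integral categories,
is answered only in part; see Section \ref{questions}. As observed in \cite{EG},
statement (B) implies the weak form of Kaplansky's sixth conjecture
(Corollary \ref{kaplansky}).

Statement (B) was known for weakly group-theoretical categories and primes not
dividing $\dim(\C)$ \cite[Proposition 2.9]{EG}. Uniqueness was known for primes
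not dividing $\dim(\C)$ (\cite[Section 9]{ENO1}, \cite{Et}). The weak form of
Kaplansky's conjecture was known for the prime $2$ \cite{KSZ}, and the full
conjecture is known in special cases, including the weakly group-theoretical one
\cite{ENO2}. Burciu \cite{Bu1,Bu2} proved theorems of Ito--Michler type for
weakly integral modular categories, and for conjugacy class dimensions in weakly
integral braided categories; these do not address reductions.

The paper is organized as follows. In Section 2 we prove (C), and give
conditions under which good primes pass to dual categories and to graded
extensions. The main tool is a theorem of Coulembier, Stroi\'nski and Zorman. In
Section 3 we treat weakly group-theoretical categories. In Section 4 we use
harmonic maps to buildings to show that braid groups act in a ribbon fusion
category with eigenvalues which are algebraic units. In Section 5 we deduce (B)
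by invariant theory, and in Section 6 we treat braided categories. Section 7
lists what remains open.

\section{Good and bad primes}

We use \cite{EGNO} for standard facts on fusion categories. The word ``unit'',
applied to a scalar, means a $p$-adic unit unless stated otherwise.

Let $K\supset\Qpb$ be an algebraically closed, spherically complete valued field
with value group $\mathbb R$ and residue field $k=\Fpb$ (see \cite{Po}). Let $O$
be its valuation ring, and $\m$ the maximal ideal. Every ultrametric norm on a
finite-dimensional $K$-space has an orthonormal basis. Thus norms correspond
bijectively to {\em lattices}, i.e., free $O$-submodules of full rank.

Enlarging the field is harmless, by Robinson's theorem \cite{Ro}: a finite
system of polynomial equations, inequations and conditions $|f|\le|g|$ over
$\Qpb$ which has a solution in some valued extension of $\Qpb$ has a solution in
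$\Qpb$. In particular, this applies to the existence of bases in which finitely
many given tensors have $p$-integral entries. We extend scalars to $K$ without
changing notation.

Let $a,b,c,\dots$ run over the simple objects of $\C$, and put
$V_{ab}^c=\Hom(c,a\otimes b)$. The associativity constraint is a collection of
isomorphisms
\begin{equation}\label{F}
F^{abc}_d:\ \bigoplus_eV_{ab}^e\otimes V_{ec}^d\longrightarrow
\bigoplus_fV_{bc}^f\otimes V_{af}^d .
\end{equation}

\begin{definition}
A {\bf lattice system} for $\C$ is a choice of lattices
$L_{ab}^c\subset V_{ab}^c$ for which all the maps \eqref{F} and their inverses
are $p$-integral.
\end{definition}

\begin{lemma}\label{lattice}
The prime $p$ is good for $\C$ if and only if $\C$ has a lattice system.
\end{lemma}

\begin{proof}
The ``only if'' part is clear. Given a lattice system, we may assume by
Robinson's theorem that it is defined over $\Zpb$. By the triangle axiom, the
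unit isomorphisms in the lines $V_{a\one}^a$ and $V_{\one b}^b$ all have the same
norm. After multiplying all lattices by one scalar, we may assume that this norm
is $1$. We then have a semisimple monoidal category over $\Zpb$.

It remains to check rigidity. The entries of $F^{aa^*a}_a$ and of its inverse at
$e=f=\one$ are $p$-integral, and their product is $1/|a|^2$. Since $|a|^2$ is an
algebraic integer, both entries are units. Hence the evaluations and
coevaluations for the left and right duals of $a$ can be chosen $p$-integral.
\end{proof}

Fix a lattice system for $\C$. It defines a category $\C_O$ over $O$ and a
fusion category $\C_k$ over $k$. A lattice in an object $X\in\C$ is a choice of
lattices in all spaces $\Hom(a,X)$; it is an object of $\C_O$. An {\em order} in
an algebra is a lattice containing the identity and closed under multiplication.

Let $A\in\C$ be a separable algebra with multiplication $\mu$ and identity
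$\eta:\one\to A$. Assume that $A$ is connected, i.e., $\dim\Hom(\one,A)=1$, and
let $\varepsilon:A\to\one$ satisfy $\varepsilon\eta=1$. Then $A$ is a simple
right $A$-module. The pairing $\varepsilon\mu$ gives a nonzero map of right
modules from $A$ to its dual, so it is nondegenerate. Thus $A$ is a Frobenius
algebra, with a comultiplication $\Delta$, and we define a scalar $\delta(A)$ by
$$
\mu\Delta=\delta(A)\,\id_A .
$$

We will need two examples. If $A=\bigoplus_{h\in H}u_h$ is a twisted group
algebra, with distinct invertible objects $u_h$, then $\delta(A)=|H|$. If $X$ is
simple, then for any nonzero counit $\varepsilon$ on $X\otimes X^*$, normalized
or not, the definition of the squared norm gives
\begin{equation}\label{matrix}
(\varepsilon\eta)\cdot\mu\Delta=|X|^2\,\id .
\end{equation}
In particular, $\delta(X\otimes X^*)=|X|^2$.

The following result is the key to this section. It holds over an algebraically
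closed field of any characteristic.

\begin{theorem}[Coulembier--Stroi\'nski--Zorman \cite{CSZ}]\label{csz}
An algebra in a finite tensor category is exact if and only if it has no nonzero
nilpotent ideals. In particular, an algebra in a fusion category with no such
ideals has a semisimple category of modules.
\end{theorem}

\begin{proposition}\label{order}
A connected separable algebra $A\in\C$ has an order $\Lambda$ such that the
category of right $\Lambda_k$-modules in $\C_k$ is semisimple. If $\delta(A)$ is
a unit, then $\Lambda$ is separable.
\end{proposition}

\begin{proof}
If $L$ is a lattice in $A$ and $c\ne0$ is small, then $\Lambda_0=O\eta+cL$ is an
order. For any order $\Lambda$, the subring $\Hom(\one,\Lambda)$ of $K$ is a
finitely generated $O$-module, so it equals $O$. Hence $\varepsilon\mu$ is
$p$-integral on $\Lambda$. Thus all orders containing $\Lambda_0$ lie in the
lattice dual to $\Lambda_0$. The infimum of the norms attached to a chain of such
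orders is therefore a norm, and it again defines an order. By Zorn's lemma, there
is a maximal order $\Lambda$.

Suppose that $\Lambda_k$ has a nonzero ideal of square zero. Lift it to a direct
summand $J$ of the object $\Lambda$. For some nonzero $b\in\m$ we have
$$
\Lambda J+J\Lambda\subset J+b^2\Lambda,\qquad JJ\subset b^2\Lambda .
$$
Then $\Lambda+b^{-1}J$ is a larger order, a contradiction. So Theorem \ref{csz}
applies to $\Lambda_k$, which proves the first claim.

Since $\Hom(\one,\Lambda_k)=k$, the right module $\Lambda_k$ is now simple. As
above, $\varepsilon\mu$ is nondegenerate on $\Lambda_k$, so $\Delta$ is
$p$-integral. If $\delta(A)$ is a unit, then $\delta(A)^{-1}\Delta$ splits the
multiplication of $\Lambda$ as a map of bimodules.
\end{proof}

\begin{theorem}\label{modules}
Let $p$ be good for $\C$.

(i) Every finite semisimple $\C$-module category is the generic fiber of a
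semisimple module category over any given $\Zpb$-form of $\C$.

(ii) The good reduction of $\C$ is unique up to tensor equivalence.

(iii) Let $A$ be a direct sum of connected separable algebras $A_i\in\C$ such
that all $\delta(A_i)$ are units. Then the multifusion category ${}_A\C_A$ of
bimodules has a lattice system. In particular, if $A$ is connected, then $p$ is
good for ${}_A\C_A$.
\end{theorem}

\begin{proof}
(i) We may assume that the module category is $\C_A$, with $A$ connected and
separable. Take $\Lambda$ as in Proposition \ref{order}. Let $\M_O$ be the
category of direct summands of the free modules $X\otimes\Lambda$, $X\in\C_O$.
Morphism spaces between free modules commute with base change. So the
endomorphism algebra of $\bigoplus_aa\otimes\Lambda$ is free of finite rank over
$O$ and has semisimple reduction. As $O$ is henselian and $k$ is algebraically
closed, it is a product of matrix algebras over $O$. Hence $\M_O$ is a finite sum
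of copies of the category of free $O$-modules of finite rank. It is a
$\C_O$-module category with generic fiber $\C_A$. Robinson's theorem allows us to
replace $O$ by $\Zpb$.

(ii) Let $\C_O$ and $\C'_O$ be two forms of $\C$. Apply (i) to the
$\C\boxtimes\C^{\rm op}$-module category $\C$ and the form
$\C_O\boxtimes(\C'_O)^{\rm op}$. We get a $(\C_O,\C'_O)$-bimodule category
$\M_O$. Let $M\in\M_O$ have generic fiber $\one$. The functors
$X\mapsto X\otimes M$ and $X'\mapsto M\otimes X'$ from $\C_O$ and $\C'_O$ to
$\M_O$ are bijective on simple objects, so they are equivalences. Therefore the
rule $X\otimes M\cong M\otimes\Phi(X)$ defines a tensor equivalence
$\Phi:\C_O\to\C'_O$, which we reduce modulo $\m$.

(iii) By Proposition \ref{order}, $A$ has a separable order $\Lambda$, and so
the category of $\Lambda_k$-bimodules is semisimple. Repeat the argument of (i)
with the direct summands of the free bimodules $\Lambda\otimes X\otimes\Lambda$.
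They are closed under $\otimes_\Lambda$, and include $\Lambda$ by separability.
Their morphism spaces give the required lattices.
\end{proof}

\begin{proposition}\label{extension}
Let $\E=\bigoplus_{g\in G}\E_g$ be a faithfully graded fusion category. Suppose
that $p$ is good for the trivial component $\D$, and that each $\E_g$ contains a
simple object $X_g$ for which $|X_g|^2$ is a unit. Then $p$ is good for $\E$.
\end{proposition}

Note that $p$ may divide $|G|$. For example, all primes are good for a pointed
category.

\begin{proof}
Put $A_g=X_g\otimes X_g^*\in\D$. The functors
$Y\mapsto X_g\otimes Y\otimes X_h^*$ identify $\E_{g^{-1}h}$ with the category of
$(A_g,A_h)$-bimodules in $\D$, compatibly with tensor products. Apply Theorem
\ref{modules}(iii) to $\bigoplus_gA_g$. We obtain lattices
$L_{ab}^c(g)\subset V_{ab}^c$, for $g\in G$ and simple $a,b,c\in\E$, such that
$F^{abc}_d$ identifies
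\begin{equation}\label{family}
\bigoplus_eL_{ab}^e(g)\otimes L_{ec}^d(g)\quad\text{with}\quad
\bigoplus_fL_{bc}^f(g\deg a)\otimes L_{af}^d(g).
\end{equation}

The norms on a finite-dimensional $K$-space form the extended building of the
general linear group, which is a complete CAT(0) space \cite{BT,Pa}. Any two
norms have a common orthogonal basis, and the geodesic between them is given by
weighted geometric means in this basis. Hence geodesics are compatible with
direct sums and tensor products. It follows that the families satisfying
\eqref{family} form a nonempty closed convex subset of a finite product of
buildings. The group $G$ acts on it isometrically, by left translation of $g$. By
the Bruhat--Tits fixed point lemma, there is a family which does not depend on
$g$. This is a lattice system for $\E$.
\end{proof}

\section{Bad primes for weakly group-theoretical categories}

Recall that a fusion category is {\em weakly group-theoretical} if it is Morita
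equivalent to an iterated graded extension of the category of vector spaces
\cite{ENO2}. Such a category is weakly integral. In any weakly integral category,
$|V|^2=\FP(V)^2$ is an integer for every simple $V$ \cite[Section 8]{ENO1}.

Let $\E$ be faithfully graded by a finite group $G$. By a {\em graded group
algebra} of a subgroup $H\subset G$ we mean an algebra $A=\bigoplus_{h\in H}u_h$,
where $u_h\in\E_h$ is invertible and the multiplication maps
$u_h\otimes u_{h'}\to u_{hh'}$ are isomorphisms.

An $A$-bimodule is the same as an equivariant object for the action
$X\mapsto u_h\otimes X\otimes u_{h'}^{-1}$ of $H\times H$ on $\E$. So the simple
bimodules $V_{X,\rho}$ are labeled by the orbit of a simple object $X\in\E$ and an
irreducible projective representation $\rho$, with a certain cocycle, of its
stabilizer $H_X$. If $X\in\E_g$, the first projection embeds $H_X$ into
$H\cap gHg^{-1}$. The dimension of a bimodule in ${}_A\E_A$ is its dimension in
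$\E$ divided by $|H|$, so
\begin{equation}\label{dim}
\FP(V_{X,\rho})=[H:H_X]\cdot\dim(\rho)\cdot\FP(X).
\end{equation}
For $X=\one$, the representation $\rho$ runs over the ordinary irreducible
representations of $H$.

\begin{lemma}\label{structure}
Every weakly group-theoretical category $\C$ has the form ${}_A\E_A$, where $\E$
is a graded extension of a pointed category and $A$ is a graded group algebra.
\end{lemma}

\begin{proof}
Let $\Rep(G)$ be a maximal Tannakian subcategory of $\Z(\C)$. The
de-equivariantization of its centralizer is the core of $\Z(\C)$. It follows from
Natale's theorem \cite{Na} that this core is pointed; see
\cite[Proposition 3.10]{GN}. The core is Witt equivalent to $\Z(\C)$, so it has
the form $\Z(\D)$ \cite[Section 5]{DMNO}. By \cite[Theorem 1.3]{ENO2}, $\C$ is
Morita equivalent to a $G$-extension $\mathcal N$ of $\D$. Write
$\C={}_B\mathcal N_B$, with $B$ connected and separable.

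The degree $1$ part $B_1$ of $B$ is a connected separable algebra in $\D$, since
it is an internal endomorphism algebra for the action of $\D$ on $\mathcal N_B$.
The category $\E={}_{B_1}\mathcal N_{B_1}$ is faithfully $G$-graded. Its trivial
component has the pointed center $\Z(\D)$, hence is pointed. The algebra $B$
becomes a connected separable algebra $A\in\E$ with $A_1=\one$, and
$\C={}_A\E_A$.

Let $X$ be a simple subobject of $A_h$. By comparing degrees,
$$
\Hom_A(X\otimes A,X\otimes A)=\Hom(X,X\otimes A_1)
$$
is one-dimensional. So the right module $X\otimes A$ is simple, and the
multiplication $X\otimes A\to A$ is an isomorphism. Hence $X$ is invertible,
$A_h=X$, and $A$ is a graded group algebra.
\end{proof}

As in \cite{EG}, we rely on the following consequence of the classification of
finite simple groups.

\begin{theorem}[Ito--Michler \cite{Mi}]\label{im}
If no irreducible character of a finite group has degree divisible by $p$, then
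the group has a normal abelian Sylow $p$-subgroup.
\end{theorem}

\begin{theorem}\label{wgt}
A prime $p$ is bad for a weakly group-theoretical category $\C$ if and only if
$p$ divides $\FP(V)^2$ for some simple object $V\in\C$.
\end{theorem}

\begin{proof}
One direction is \cite[Proposition 2.4]{EG}. For the other, assume that $p$
divides no $\FP(V)^2$, and write $\C={}_A\E_A$ as in Lemma \ref{structure}.

We begin as in the proof of \cite[Theorem 3.5]{EG}. By \eqref{dim} for $X=\one$
and Theorem \ref{im}, the Sylow $p$-subgroup $S$ of $H$ is normal in $H$. By
\eqref{dim} for $X\in\E_g$, the index of $H\cap gHg^{-1}$ in $H$ is prime to $p$.
Hence $g^{-1}Sg\subset H$ for all $g$, and so $S$ is normal in $G$.

Put $A_S=\bigoplus_{s\in S}u_s$ and $\E'={}_{A_S}\E_{A_S}$. This category is
faithfully graded by $G/S$. In it, $A$ is a graded group algebra of $H/S$, and
$\C={}_A\E'_A$. Formula \eqref{dim} for the pair $(\E',H/S)$ shows that $p$ does
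not divide $\FP(Y)^2$ for any simple $Y\in\E'$.

Now use \eqref{dim} for the pair $(\E,S)$. A simple object of the trivial
component $\E'_1$ comes from a simple object $X\in\E_s=\E_1\otimes u_s$, $s\in S$,
and such an $X$ is invertible. So its dimension is a power of $p$, and therefore
equals $1$. Thus $\E'_1$ is pointed, and $p$ is good for $\E'$ by Proposition
\ref{extension}. In $\E'$ we have $\delta(A)=[H:S]$, which is a unit. Hence $p$
is good for $\C$ by Theorem \ref{modules}(iii).
\end{proof}

\section{Braid group representations}

In this section we show that the braid group representations of any ribbon
fusion category have integral eigenvalues. For quantum groups, integrality
results of this kind are known by explicit constructions; see, e.g., \cite{MW}.
The idea of applying harmonic theory to these local systems for all numbers of
strands at once is due to Godfard \cite{Go}, who used it over $\mathbb C$,
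together with Ocneanu rigidity, to construct Hodge structures. We use the
$p$-adic theory, and replace rigidity by a count of zeros.

The following theorem collects known results. Varieties are smooth, connected and
quasi-projective over $\mathbb C$.

\begin{theorem}\label{harmonic}
Let $\Bbbk$ be a finite extension of $\mathbb Q_p$. To every $\Bbbk$-local system
$\V$ on a variety $Y$, with quasi-unipotent monodromy at infinity, one can attach
algebraic symmetric differentials $s_N(\V)\in H^0(Y,S^N\Omega^1_Y)$, $N\ge1$,
depending only on the isomorphism class of $\V$, such that:

(a) $s_N(\V)$ extends to a section of $S^N(\Omega^1_{\overline Y}(\log D))$ on any
compactification $\overline Y$ with simple normal crossing boundary $D$;

(b) $s_N(\V\oplus\V')=s_N(\V)+s_N(\V')$;

(c) $s_N(f^*\V)=f^*s_N(\V)$ for every morphism of varieties $f$;

(d) if $s_N(\V)=0$ for all $N$, then all eigenvalues of the monodromy of $\V$ are
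$p$-adic units.
\end{theorem}

Let us indicate where these statements come from. One first replaces $\V$ by its
semisimplification. This operation commutes with pullback, by a theorem of
Mochizuki \cite{Mo}. A semisimple $\V$ carries a pluriharmonic norm, i.e., an
equivariant pluriharmonic map from the universal cover to the building of norms,
with controlled growth at infinity (\cite{GS} in the compact case; \cite{BDDM},
\cite[Theorem A]{DM} and \cite{BBT} in general). Near a general point this norm
has a flat orthogonal basis $(v_j)$, and
$$
s_N(\V)=\sum_j\big(\partial\log\|v_j\|\big)^N .
$$
This differential is independent of the norm and satisfies (a), by
\cite[Theorems B and C]{DM}. Taking the orthogonal sum of two norms gives (b).
Property (c) combines \cite[Theorem A(iii)]{DM} with the compatibility of the
characteristic polynomial of a pluriharmonic norm with pullback \cite{BBT}; see
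also \cite{Ey}. Finally, if all $s_N$ vanish, then the norm is constant, hence
invariant under monodromy. This gives (d).

Now let $\B$ be a ribbon fusion category over $\Qb$. Let $Y_n$ be the variety of
$n$-tuples $(z_1,\dots,z_n)$ of distinct complex numbers. The pure braid group
$\pi_1(Y_n)$ acts on $\bigoplus_a\Hom(a,X_1\otimes\dots\otimes X_n)$ for any
objects $X_i\in\B$. This gives a local system $\V(X_1,\dots,X_n)$, defined over a
finite extension of $\mathbb Q_p$ which depends only on $\B$.

By Vafa's theorem, the twist of $\B$ has finite order $r$. So the full twist of
any group of adjacent strands acts with order dividing $r$. A small loop at
infinity in $Y_n$ is conjugate to a product of commuting powers of such full
twists, and hence Theorem \ref{harmonic} applies.

Fix $N$, and let $R$ be the complexified Grothendieck ring of $\B$. By (b), the
formula
$$
\omega(X_1,\dots,X_n)=s_N(\V(X_1,\dots,X_n))
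$$
defines multilinear maps $\omega:R^n\to H^0(Y_n,S^N\Omega^1)$.

\begin{lemma}\label{rules}
(i) The map $\omega$ is equivariant under simultaneous permutations of its
arguments and of the coordinates $z_i$.

(ii) $\omega(x_1,\dots,x_{n-1},1)$ is the pullback of $\omega(x_1,\dots,x_{n-1})$
from $Y_{n-1}$.

(iii) After the substitution $z_1=z_2+t^r$, the differential
$\omega(x_1,\dots,x_n)$ extends regularly across the divisor $\{t=0\}=Y_{n-1}$.
Its pullback to this divisor is $\omega(x_1x_2,x_3,\dots,x_n)$.
\end{lemma}

\begin{proof}
We may assume that the $x_i$ are classes of objects $X_i$. Parts (i) and (ii)
follow from (c) and the corresponding isomorphisms of local systems.

For (iii), let $Y$ be the variety of tuples $(t,z_2,\dots,z_n)$ such that
$(z_2,\dots,z_n)\in Y_{n-1}$ and $z_2+t^r\ne z_j$ for $j\ge3$. The substitution
maps $Y\setminus\{t=0\}$ to $Y_n$. A loop around $\{t=0\}$ acts by the $r$-th
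power of the squared braiding of $X_1$ and $X_2$, which is trivial. So the
pullback of $\V(X_1,\dots,X_n)$ extends to a local system on $Y$.

Pushing a loop in $\{t=0\}$ to a small constant value of $t$ doubles its first
strand. By the hexagon axioms, the extended local system therefore restricts on
$\{t=0\}$ to $\V(X_1\otimes X_2,X_3,\dots,X_n)$. Its monodromy at infinity is
finite, since a small punctured disk at infinity either lies in this divisor or
misses it. Now apply (c) to the divisor and to its complement.
\end{proof}

\begin{theorem}\label{braids}
All eigenvalues of pure braids on the spaces
$\Hom(a,X_1\otimes\dots\otimes X_n)$ are units in the ring of algebraic integers.
\end{theorem}

\begin{proof}
Since $p$ and the embedding $\Qb\subset\Qpb$ are arbitrary, it suffices by (d) to
show that $\omega=0$ for every $N$. The algebra $R$ is commutative and
semisimple, so it is enough to consider $\omega(e_1,\dots,e_n)$, where the $e_i$
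are primitive idempotents.

{\em Step 1.} Suppose that two distinct idempotents $e,e'$ each occur at least
$2N+1$ times among the $e_i$. Write
$$
\omega(e_1,\dots,e_n)=\sum_{|\alpha|=N}f_\alpha(z)\,
dz_1^{\alpha_1}\cdots dz_n^{\alpha_n},
$$
and fix $\alpha$. At most $N$ of the $\alpha_l$ are nonzero. So we can choose an
index $i$ with $e_i=e$ and $\alpha_i=0$, and $N+1$ indices $j$ with $e_j=e'$ and
$\alpha_j=0$.

Consider $f_\alpha$ as a rational function of $z_i$. At a general point of the
divisor $z_i=z_l$, logarithmic $1$-forms are generated by
$(dz_i-dz_l)/(z_i-z_l)$ and the $dz_s$ with $s\ne l$. Since $\alpha_i=0$,
property (a) shows that $f_\alpha$ has a pole of order at most $\alpha_l$ there.
At a general point of $z_i=\infty$ the generators are $dz_i/z_i$ and the $dz_s$
with $s\ne i$, so $f_\alpha$ is regular there. Consequently,
$$
f_\alpha\cdot\prod_{l\ne i}(z_i-z_l)^{\alpha_l}
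$$
is a polynomial in $z_i$ of degree at most $N$.

Let $j$ be one of the chosen indices. The substitution $z_i=z_j+t^r$ replaces
$dz_i$ by a combination of $dz_j$ and $dt$. As $\alpha_i=\alpha_j=0$, the
coefficient of $dz^\alpha$ after this substitution is still $f_\alpha$. Since
$e_ie_j=0$, parts (i) and (iii) of Lemma \ref{rules} show that $f_\alpha$
vanishes at $z_i=z_j$. Our polynomial thus has $N+1$ roots, and so $f_\alpha=0$.
Hence $\omega(e_1,\dots,e_n)=0$.

{\em Step 2.} Suppose only that the $e_i$ are not all equal, say $e_1\ne e_2$.
Replace each of $e_1,e_2$ by $2N+1$ copies of itself. The resulting differential
vanishes by Step 1. Merging the copies again by Lemma \ref{rules}(iii), we get
$\omega(e_1,\dots,e_n)=0$.

{\em Step 3.} Let $n\ge2$. As the primitive idempotents add up to $1$, Step 2
gives $\omega(e,\dots,e,e)=\omega(e,\dots,e,1)$. By Lemma \ref{rules}(ii) and
induction, this differential is pulled back from $\omega(e)$. But $\omega(e)=0$,
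because every local system on $Y_1=\mathbb C$ is pulled back from a point.
\end{proof}

\begin{corollary}\label{links}
The invariant of a framed oriented link colored by simple objects of $\B$ is an
algebraic integer.
\end{corollary}

\begin{proof}
A change of framing multiplies the invariant by a root of unity. So by
Alexander's theorem we may assume that the link is the closure of a colored braid
$\beta$. The invariant is then
$\sum_a\dim(a)\Tr(\beta|_{\Hom(a,X_1\otimes\dots\otimes X_n)})$. The numbers
$\dim(a)$ are algebraic integers. So are the eigenvalues of $\beta$, since a
power of $\beta$ is pure.
\end{proof}

\section{Primes not dividing the global dimension}

Let $V_1,\dots,V_s$ be finite-dimensional vector spaces over $\Qpb$. A {\em tensor
space} is a tensor product of copies of the $V_i$ and $V_i^*$. Given elements
$T_1,\dots,T_l$ of tensor spaces, a {\em complete contraction} is a number
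obtained from a tensor product of copies of the $T_j$ by pairing off each factor
$V_i$ with a factor $V_i^*$. Such invariants were used to study semisimple Hopf
algebras by Meir \cite{Me}.

Complete contractions need not generate the ring of invariants over $\mathbb Z_p$.
Nevertheless they detect integrality. The proof adapts Haboush's use of Steinberg
modules \cite{Ha}.

\begin{proposition}\label{contraction}
If all complete contractions of $T_1,\dots,T_l$ lie in $\Zpb$, then the $V_i$
have bases in which all $T_j$ have entries in $\Zpb$.
\end{proposition}

\begin{proof}
Choose any bases. The entries of $T=(T_1,\dots,T_l)$ lie in a finite extension
$\Bbbk$ of $\mathbb Q_p$. Let $\mathfrak o$ be its ring of integers, $\pi$ a
uniformizer and $\kappa$ the residue field. Regard $G=\prod_iGL(V_i)$ and all
tensor spaces as defined over $\mathfrak o$. Then $T\in M\otimes\Bbbk$, where $M$
is a direct sum of tensor spaces. We will use the first fundamental theorem of
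invariant theory \cite{DP}: over $\mathfrak o$, as well as over $\kappa$, the
$G$-invariants in a tensor space are spanned by the products of the canonical
elements of the spaces $V_i\otimes V_i^*$.

Let $Q\subset\Bbbk[G]$ be the $\mathfrak o$-subalgebra generated by the entries of
$gT$, viewed as functions of $g\in G$. If $\pi^{-1}\notin Q$, then by Chevalley's
theorem some valuation ring of $\Bbbk(G)$ contains $Q$ and has $\pi$ in its
maximal ideal. The generic point of $G$ then makes $T$ integral over a valued
extension of $\Bbbk$, and we are done by Robinson's theorem.

So assume that $\pi^{-1}\in Q$. Put $E=\bigoplus_{j\le n}(M^*)^{\otimes j}$, and
map $E$ to $\Bbbk[G]$ by pairing with the tensor powers of $gT$. This map is
equivariant. We get an exact sequence
$$
0\to U\to E\to E'\to0
$$
of $G$-modules which are free of finite rank over $\mathfrak o$. For large $n$,
the image $E'$ contains the invariant element $\pi^{-1}$.

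We claim that some tensor space has a nonzero direct summand $S$ for which
\begin{equation}\label{onto}
\Hom_G(S,S\otimes E)\to\Hom_G(S,S\otimes E')
\end{equation}
is surjective. Let $q$ be a large power of $p$. Let $\lambda$ be the weight whose
$i$-th component is $(q-1)(n_i,n_i-1,\dots,1)$, where $n_i=\dim V_i$. The induced
module $\mathrm{St}=H^0(\lambda)$ over $\kappa$ is a Steinberg module twisted by
a character. It is simple, so it is also a Weyl module and a tilting module
\cite[II.3.18]{Ja}. An indecomposable tilting module for $GL(V)$ whose highest
weight is a $p$-regular partition is a summand of a tensor power of $V$ (see
\cite{BK}). Hence $\mathrm{St}$ is a summand of a tensor space over $\kappa$. By
the first fundamental theorem and lifting of idempotents, it is the reduction of
a summand $S$ of a tensor space over $\mathfrak o$.

For large $q$, the sum of $\lambda$ and any weight of $U$ is dominant. By the
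tensor identity and Kempf's vanishing theorem, $\mathrm{St}\otimes U_\kappa$ then
has a good filtration. So
$\mathrm{Ext}^1_G(\mathrm{St},\mathrm{St}\otimes U_\kappa)=0$
\cite[II.4.13]{Ja}, and the analog of \eqref{onto} over $\kappa$ is surjective.
The source of \eqref{onto} surjects onto its analog over $\kappa$, by the first
fundamental theorem. The target of \eqref{onto}, taken modulo $\pi$, embeds in its
analog over $\kappa$. The claim now follows from Nakayama's lemma.

Choose $\Phi\in\Hom_G(S,S\otimes E)$ lifting $\id_S\otimes\pi^{-1}$, and extend
it by zero to the ambient tensor space. Pairing the factor $E$ with the tensor
powers of $T$ gives an operator $\Phi(T)$, equal to $\pi^{-1}$ times the
projector onto $S$. By the first fundamental theorem, $\Tr(\Phi(T)^j)$ is an
$\mathfrak o$-linear combination of complete contractions. Thus
$\pi^{-j}\operatorname{rank}(S)\in\mathfrak o$ for all $j$, which is absurd.
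\end{proof}

\begin{proposition}\label{nondeg}
Let $\B$ be a nondegenerate braided fusion category such that $\dim(\B)$ is a
unit. Then $p$ is good for $\B$.
\end{proposition}

\begin{proof}
We do not assume that $\B$ is pivotal, so we use its pivotalization
$\widetilde\B$ \cite[Section 7.21]{EGNO}. This is a ribbon fusion category of
dimension $2\dim(\B)$, with a faithful braided functor to $\B$. Every simple
object of $\B$ has two simple lifts, which differ by the nontrivial lift $\sigma$
of $\one$. The transparent simple objects of $\widetilde\B$ are $\one$ and
$\sigma$. Choose one lift of each simple $a\in\B$, denote it again by $a$, and
let $d_a$ be its dimension.

A {\em word} $W$ is a tensor product of such objects and their duals, regarded as
an object of $\B$. A {\em tangle morphism} between words is a $\Zpb$-linear
combination of morphisms given by framed oriented tangles, colored by simple
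objects of $\widetilde\B$. By Corollary \ref{links}, every tangle morphism
$\one\to\one$ lies in $\Zpb$.

The projector $P_W$ onto the $\one$-isotypic part of $W$ in $\B$ is a tangle
morphism. Indeed, encircle $W$ by a loop colored by
$$
\frac1{\dim(\B)}\sum_ad_a\,a .
$$
The two lifts of $a$ make equal contributions, so this is the same as averaging
over all simple objects of $\widetilde\B$. By \cite[Lemma 2.13]{Mu}, the result
is the projector onto the transparent part of $W$ in $\widetilde\B$, and its image
in $\B$ is $P_W$. This is the only place where we use that $\dim(\B)$ is a unit.

Put $H(W)=\Hom_\B(\one,W)$. The space $H(W_1)\otimes\dots\otimes H(W_r)$ is the
image of $P_{W_1}\otimes\dots\otimes P_{W_r}$ in $H(W_1\cdots W_r)$. Call a linear
map between two such spaces {\em admissible} if it is induced by a tangle
morphism. Admissible maps are closed under composition and tensor product. They
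include the permutations of the factors, which are induced by braidings.

The trace of an admissible endomorphism lies in $\Zpb$. To see this, represent it
by a tangle morphism $\phi:W\to W$ which has been composed on both sides with the
tensor product of the projectors. Then $\phi$ is a sum of morphisms factoring
through $\one$. By naturality of the braiding $c$, the trace in question equals
$$
\ev_W\circ c_{W,W^*}\circ(\phi\otimes\id)\circ\coev_W ,
$$
which is a tangle morphism $\one\to\one$. A complete contraction of admissible
maps is the trace of their tensor product composed with a permutation. So all
such contractions lie in $\Zpb$.

By Lemma \ref{lattice} and Proposition \ref{contraction}, it remains to show that
the blocks of \eqref{F} and of its inverse are admissible. Here we identify
$V_{ab}^c$ with $H(abc^*)$, and $\Hom(d,a\otimes b\otimes c)$ with $H(abcd^*)$,
using $\coev$. Both sides of \eqref{F} are decompositions of $H(abcd^*)$. So it is
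enough to check that the inclusions of their summands, and the projections onto
them, are admissible.

The inclusion of $V_{bc}^f\otimes V_{af}^d=H(bcf^*)\otimes H(afd^*)$ is obtained
by braiding the block $bcf^*$ past $a$ and applying $\ev:f^*f\to\one$. For the
projection, insert the cup $\one\to f^*f$ after $c$, apply $P_{bcf^*}$, braid the
block $bcf^*$ back past $a$, and multiply by $d_f$. To verify this formula, let
$u\in V_{bc}^{f'}$. Then
$$
P_{bcf^*}\circ(u\otimes\id)=(u\otimes\id)\circ P_{f'f^*}.
$$
The projector $P_{f'f^*}$ is zero for $f'\ne f$. For $f'=f$, it is $d_f^{-1}$
times the composite of the cap $ff^*\to\one$ and the cup $\one\to ff^*$. So by
the zigzag identity, our map kills the summands with $f'\ne f$ and is the
identity on the summand with $f'=f$. The summands
$H(abe^*)\otimes H(ecd^*)$ are treated in the same way, with no braiding needed.
\end{proof}

\begin{theorem}\label{global}
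Let $\C$ be any fusion category. If $\dim(\C)$ is a $p$-adic unit, then $p$ is
good for $\C$.
\end{theorem}

\begin{proof}
The center $\Z(\C)$ is nondegenerate, of dimension $\dim(\C)^2$
\cite{ENO1,DGNO}. So $p$ is good for it by Proposition \ref{nondeg}.

Let $I$ be the right adjoint of the forgetful functor $\Z(\C)\to\C$, and let
$A=I(\one)$. This is a connected separable commutative algebra, and the tensor
category of right $A$-modules is $\C$ \cite[Lemma 3.5]{DMNO}. Thus $\C$ is a
fusion subcategory of ${}_A\Z(\C)_A$. A lattice system restricts to fusion
subcategories. So by Theorem \ref{modules}(iii), it suffices to prove that
$\delta(A)=\dim(\C)$.

As an algebra in $\C$, $A$ is the direct product of the algebras $a\otimes a^*$
over all simple $a$ \cite[Section 3]{Sh}. The counit $\varepsilon$ restricts to a
nonzero counit on each factor. Let $t_a$ be its value on the identity of
$a\otimes a^*$. Then $\sum_at_a=1$, while $t_a\delta(A)=|a|^2$ by \eqref{matrix}.
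Summing over $a$, we get $\delta(A)=\dim(\C)$.
\end{proof}

Recall that the adjoint subcategory $\C_\ad$ is generated by the objects
$a\otimes a^*$, and is the trivial component of the universal grading of $\C$.

\begin{corollary}\label{adjoint}
If $\dim(\C_\ad)$ is a $p$-adic unit, then $p$ is good for $\C$.
\end{corollary}

\begin{proof}
In each component of the universal grading, the squared norms of the simple
objects add up to $\dim(\C_\ad)$ \cite[Corollary 4.28]{DGNO}. They are algebraic
integers, so one of them is a unit. Now apply Theorem \ref{global} to $\C_\ad$,
and use Proposition \ref{extension}.
\end{proof}

\begin{corollary}\label{kaplansky}
Let $V$ be a simple object of a fusion category $\C$. Every prime of the ring of
algebraic integers which divides $|V|^2$ divides $\dim(\C)$. In particular, if
$V$ is a simple module over a semisimple Hopf or quasi-Hopf algebra $H$ over an
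algebraically closed field of characteristic zero, then every prime factor of
$\dim V$ divides $\dim H$.
\end{corollary}

\begin{proof}
Combine Theorem \ref{global} with \cite[Proposition 2.4]{EG}, for all embeddings
$\Qb\subset\Qpb$. For $\C=\Rep(H)$, which is defined over $\Qb$, we have
$|V|^2=(\dim V)^2$ and $\dim(\C)=\dim H$.
\end{proof}

\section{Bad primes for braided categories}

In this section weakly integral categories carry the spherical structure with
$d_X=\FP(X)$. We write $\B'$ for the M\"uger center of a braided category $\B$.

The next lemma is a variant of Burnside's theorem on zeros of characters. For
modular categories it is due to Burciu and Palcoux \cite{BP}; see also
\cite{Bu1,Bu2}.

\begin{lemma}\label{burnside}
Let $\B$ be a weakly integral braided fusion category. Suppose that for every
simple $X$, the only simple object of $\B'$ occurring in $X\otimes X^*$ is $\one$.
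Then $\dim(\B_\ad)$ divides $\prod_Xd_X^2$, the product being over all simple
objects.
\end{lemma}

\begin{proof}
The braiding and its reverse give two embeddings $X\mapsto X^\pm$ of $\B$ into
$\Z(\B)$, whose images intersect in $\B'$. For simple $X$, put
$Z_X=X^+\otimes(X^*)^-$. Its endomorphism space is isomorphic to
$\Hom((X^*\otimes X)^+,(X^*\otimes X)^-)$, which is one-dimensional by
assumption. So $Z_X$ is simple.

Let $\chi$ be a character of the Grothendieck ring of $\B$, and put
$f_\chi=\sum_X\chi(X)\chi(X^*)$. By \cite[Theorem 2.13]{Os} (see also
\cite[Section 2]{Bu2}), there is a simple $Y\in\Z(\B)$ with
$d_Y=\dim(\B)/f_\chi$ such that the $S$-matrix of $\Z(\B)$ satisfies
$S_{Z,Y}=d_Y\chi(Z)$ for all $Z$. Here $\chi$ is applied to the underlying object
of $Z$. Hence
$$
\alpha_X(\chi):=\frac{\dim(\B)}{f_\chi}\cdot\frac{\chi(X)\chi(X^*)}{d_X^2}
=\frac{S_{Z_X,Y}}{d_{Z_X}}
$$
is an algebraic integer. These numbers are nonnegative, and
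$\sum_Xd_X^2\alpha_X(\chi)=\sum_Xd_X^2$. Since $d_X^2\in\mathbb Z$, the Galois
conjugates of $\alpha_X(\chi)$ are the numbers $\alpha_X(\chi')$ for the
conjugate characters $\chi'$.

Suppose that $\chi$ vanishes on no simple object. Then each $\alpha_X(\chi)$ is a
totally positive algebraic integer. The mean of its conjugates is at least $1$,
with equality only if $\alpha_X(\chi)=1$. Averaging the above identity over the
conjugates of $\chi$, we find that $\alpha_X(\chi)=1$ for all $X$. Taking
$X=\one$ gives $f_\chi=\dim(\B)$, and then $\chi(X\otimes X^*)=d_X^2$ for all $X$.
As $|\chi(X)|\le d_X$ always holds, $\chi$ agrees with $\FP$ on $\B_\ad$.

It follows that
$$
\prod_X\frac{X\otimes X^*}{d_X^2}
=\frac1{\dim(\B_\ad)}\sum_{X\in\B_\ad}d_X\,X
$$
in the complexified Grothendieck ring. Indeed, a character takes the value $1$ on
both sides if it agrees with $\FP$ on $\B_\ad$, and the value $0$ otherwise. Now
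compare the coefficients of $\one$.
\end{proof}

\begin{theorem}\label{braided}
A prime $p$ is bad for a weakly integral braided fusion category $\C$ if and only
if $p$ divides $\FP(V)^2$ for some simple object $V\in\C$.
\end{theorem}

\begin{proof}
Again, only one direction needs proof. Assume that $p$ divides no $\FP(V)^2$. By
Deligne's theorem, $\C'=\Rep(G,z)$ for a finite group $G$ and a central element
$z$ with $z^2=1$. By Theorem \ref{im}, $G$ has a normal abelian Sylow
$p$-subgroup $S$. The subgroup $N=\langle S,z\rangle$ is normal and abelian, and
$\Gamma=G/N$ has order prime to $p$.

Let $\B$ be the de-equivariantization of $\C$ by the Tannakian subcategory
$\Rep(\Gamma)$. It is weakly integral and braided, and $\B'=\Rep(N,z)$ is pointed
\cite[Section 4]{DGNO}. The category $\C=\B^\Gamma$ is the category of bimodules
over the group algebra of $\Gamma$ in $\B\rtimes\Gamma$. So by \eqref{dim}, $p$
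does not divide $d_X^2$ for any simple $X\in\B$. By Proposition \ref{extension}
and Theorem \ref{modules}(iii), it suffices to show that $p$ is good for $\B$.

Let $X\in\B$ be simple. The simple objects $t\in\B'$ occurring in $X\otimes X^*$
are those with $t\otimes X\cong X$. They form a subgroup $T$ of the character
group of $N$. Their sum is a connected separable subalgebra of $X\otimes X^*$, and
$X\otimes X^*$ is a bimodule over it. So $d_X^2/|T|$ is an algebraic integer, and
$|T|$ is prime to $p$. Hence every $t\in T$ is trivial on $S$. Moreover, $t$ is
transparent, so the twists satisfy $\theta_X=\theta_{t\otimes X}=\theta_t\theta_X$.
Thus $t(z)=\theta_t=1$, and $T$ is trivial.

By Lemma \ref{burnside}, $p$ does not divide $\dim(\B_\ad)$. So $p$ is good for
$\B$ by Corollary \ref{adjoint}.
\end{proof}

\section{Conjectures and questions}\label{questions}

We have not settled \cite[Question 5.2(i)]{EG} in full. What is left of it is the
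following.

\begin{question}
Let $\C$ be an integral fusion category which is not weakly group-theoretical and
admits no braiding. Let $p$ divide $\dim(\C_\ad)$, but not the dimension of any
simple object. Is $p$ good for $\C$?
\end{question}

It is an open problem whether any weakly integral fusion category fails to be
weakly group-theoretical \cite[Question 2]{ENO2}. So Theorem \ref{wgt} covers all
integral categories known at present.

Corollary \ref{kaplansky} gives no information on the exponents of the primes,
and so it does not prove Kaplansky's conjecture itself. On the other hand,
Theorem \ref{braids} holds at all primes, good or bad. This suggests the following
question.

\begin{question}
Is every fusion category, at every prime $p$, the generic fiber of a lift of a
finite (possibly nonsemisimple) tensor category over $\Fpb$?
\end{question}

\end{document}
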